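\documentclass[reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\bA}{{\mathbf A}}
\newcommand{\bV}{{\mathbf V}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\fA}{{\mathfrak A}}
\newcommand{\fM}{{\mathfrak M}}
\newcommand{\fS}{{\mathfrak S}}
\newcommand{\fW}{{\mathfrak W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\Ker}{\operatorname{Ker}}

\begin{document}

\title[Transitive algebras containing shifts]{Transitive algebras containing the Fock and Bergman shifts: Arveson's density theorem and transfer-function realizations}
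\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Arveson, a weakly closed transitive algebra containing the shift on the Hardy space of the disk is the algebra of all operators. The corresponding question for the Bergman shift has long been open. We show that the theorem fails for the Bergman shift, for the shifts on the Hardy spaces of the ball and the polydisk in dimension at least two, and for the shifts on the Fock space. We determine its exact range of validity in the commutative and the noncommutative Dirichlet scales, and among row isometries. The main step is a realization theorem: each of these irreducible tuples is the state tuple of a controllable and observable realization of a power series of infinite multiplicity.
\end{abstract}

\maketitle

\section{Introduction}\label{S:Intro}

A principal motive for the functional models of de Branges--Rovnyak and of Sz.-Nagy--Foia\c s was the study of invariant subspaces. Ball, Bolotnikov and Fang \cite{BBF} developed the de Branges--Rovnyak model on the Fock space, and found that its realization theory stays closer to the univariate theory than does that of the Drury--Arveson space. Here we take up a classical application of the invariant subspace theory of the shift, Arveson's density theorem. For it the comparison comes out the other way, and the reason again lies in realization theory. We begin with the known results.

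Hilbert spaces are complex and separable, and algebras of operators contain the identity. An algebra $\fW\subset\cL(\cX)$ is {\em transitive} if its only closed invariant subspaces are $\{0\}$ and $\cX$. By a {\em proper transitive algebra} we mean one which is also closed in the weak operator topology and different from $\cL(\cX)$. Kadison's transitive algebra problem asked whether such algebras exist (see \cite{RR}). A set of operators has the {\em transitive algebra property} if it is contained in no proper transitive algebra. This property is preserved by similarity.

\begin{theorem}\label{T:I1}
Each of the following has the transitive algebra property:
\begin{enumerate}
\item the shift on $H^2({\mathbb D})$, and any maximal abelian von Neumann algebra \cite{Arv};
\item any abelian von Neumann algebra of finite uniform multiplicity \cite{DP};
\item the shift on the Dirichlet space \cite{Ric};
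\item the multiplier algebra of a Hilbert space of analytic functions with a complete Nevanlinna--Pick kernel, such as the Drury--Arveson space \cite{CGW}.
\end{enumerate}
\end{theorem}

The conspicuous omission from this list is the Bergman shift. Its case was studied by Aleman, Perfekt, Richter and Sundberg \cite{APRS}, who constructed invariant graph subspaces of the Bergman shift that are beyond the reach of the classical arguments. Kadison's problem itself was recently solved in two preprints of OpenAI.

\begin{theorem}\label{T:I2}
\begin{enumerate}
\item There is a proper transitive algebra on $\ell^2$ \cite{O1}.
\item The hyperfinite ${\rm II}_1$ factor $\mathcal R$ contains an operator having no invariant projection in $\mathcal R$ other than $0$ and $I$ \cite{O2}.
\end{enumerate}
\end{theorem}

The algebra in \cite{O1} is the commutant of a nonscalar operator, and a single operator without invariant subspaces has since been announced \cite{Cl}. Algebras of these kinds cannot contain any of the shift tuples considered below. Indeed, the adjoints of the shifts have a one-dimensional joint kernel. If $Y$ commutes with a transitive algebra containing the shifts, then $Y^*$ therefore has an eigenvector, and transitivity forces $Y$ to be scalar.

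To state our results, let $\cF_d$ be the free semigroup on $d<\infty$ letters, let $|\alpha|$ denote the length of a word, and let $z=(z_1,\dots,z_d)$ be noncommuting indeterminates. A {\em weight} is a positive sequence $\omega=(\omega_n)_{n\ge0}$ with $\omega_{n+1}/\omega_n\to1$. The weighted Fock space is
$$
H^2_\omega(\cF_d)=\Big\{f=\sum_{\alpha\in\cF_d}f_\alpha z^\alpha\colon\ \|f\|^2=\sum_\alpha\omega_{|\alpha|}|f_\alpha|^2<\infty\Big\}.
$$
Its shifts are the operators $S^L_j\colon f\mapsto z_jf$. Reversal of words carries them to the right shifts. The symmetrized space $\cH_\omega({\mathbb B}^d)$ is the space on the unit ball of $\C^d$ with reproducing kernel $\sum_n\omega_n^{-1}\langle\lambda,\zeta\rangle^n$, and its shifts are the multiplications by the coordinates.

\begin{theorem}\label{T:main}
Let $s\in{\mathbb R}$ and $\omega_n=(n+1)^s$.
\begin{enumerate}
\item For $d\ge1$, the shift tuple on $\cH_\omega({\mathbb B}^d)$ has the transitive algebra property if and only if $s\ge0$.
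\item For $d\ge2$, the shift tuple on $H^2_\omega(\cF_d)$ has the transitive algebra property if and only if $s>1$.
\end{enumerate}
In particular, the Bergman shift is contained in a proper transitive algebra, and so is the multiplier algebra of the Fock space for $d\ge2$.
\end{theorem}

Up to equivalent norms, the values $s=0$, $1-d$ and $-d$ in (1) give the Drury--Arveson, Hardy and Bergman spaces of the ball. The value $s=0$ in (2) gives the Fock space $H^2(\cF_d)$. The ``if'' statements follow from known results, and the ``only if'' statements are new. They come from the following theorem. For a tuple $\bA=(A_1,\dots,A_d)$ we write $Z(z)A=\sum_jz_jA_j$, as in \cite{BBF}.

\begin{theorem}\label{T:real}
Let $\bA$ be the shift tuple on $\cX$, where either $\cX=\cH_\omega({\mathbb B}^d)$ and $\omega_n\to0$, or $\cX=H^2_\omega(\cF_d)$, $d\ge2$ and $\sum_n\omega_n^{-1}=\infty$. Then there are a bounded operator $B\colon\ell^2\otimes\ell^2\to\cX$ with dense range, a bounded injective operator $C\colon\cX\to\ell^2\otimes\ell^2$, and a formal power series $F$ with coefficients in $\cL(\ell^2)$, such that
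$$
C(I-Z(z)A)^{-1}B=F(z)\otimes I_{\ell^2}.
$$
\end{theorem}

This should be compared with \cite[Theorem 4.3]{BBF}, by which an observable coisometric realization is unique up to unitary equivalence. The state tuple of such a realization of $S\otimes I_{\ell^2}$ must have infinite multiplicity. Without the metric constraint, minimal realizations are unique only up to an unbounded similarity (see \cite{Hel}), and Theorem \ref{T:real} shows that the multiplicity can then be lost altogether. We use this to transplant an arbitrary algebra on $\ell^2$ to an algebra containing the shifts. The construction of $B$ and $C$ uses Scott Brown's approximation technique \cite{Br}, in the form developed in \cite{ABFP,BFP}. That technique is ordinarily used to produce invariant subspaces, as in the reduction of the invariant subspace problem to the Bergman shift in \cite{ABFP}. The new requirement here is that the vectors produced be total on both sides.

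The paper is organized as follows. Section \ref{S:transfer} shows how transitive algebras pass from the coefficient space of a minimal realization to its state space. Section \ref{S:scalar} proves an abstract form of Theorem \ref{T:real}. Since \cite{O1} is a preprint, Section \ref{S:seed} supplies a short proof of Theorem \ref{T:I2}(1). Theorems \ref{T:main} and \ref{T:real} are proved in Section \ref{S:shifts}, together with the case of the polydisk. Section \ref{S:row} determines which row isometries have the transitive algebra property. One case there uses Theorem \ref{T:I2}(2), and nothing else in the paper depends on a preprint.

\section{Minimal realizations and transitive algebras}\label{S:transfer}

Let $\fA\subset\cL(\cX)$ be an algebra, $\cX\ne\{0\}$. A {\em system} for $\fA$ over a Hilbert space $\cE$ consists of countably many bounded operators $B_k\colon\cE\to\cX$ and $C_j\colon\cX\to\cE$. Its {\em coefficients} are the operators $C_jaB_k$ with $a\in\fA$. It is {\em minimal} if it is controllable and observable, that is, if
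$$
\bigvee_{a\in\fA,\,k}\Ran aB_k=\cX\qquad\text{and}\qquad\bigcap_{a\in\fA,\,j}\Ker C_ja=\{0\}.
$$
Suppose that the coefficients lie in a weakly closed algebra $\fW\subset\cL(\cE)$. Let $\widehat\fW$ be the weakly closed linear span of $\fA$ and of the operators
\begin{equation}\label{gens}
aB_kWC_ja'\qquad(a,a'\in\fA,\ W\in\fW).
\end{equation}
A product of two operators of the form \eqref{gens} has the same form. Hence $\widehat\fW$ is an algebra containing $\fA$. Checking on the spanning operators, we also get
\begin{equation}\label{back}
C_j\widehat\fW B_k\subset\fW\quad\text{for all }j,k.
\end{equation}

We shall use the elementary fact that a proper transitive algebra $\fW$ contains no operator $R$ of rank one. Otherwise, since $\fW$ and $\fW^*$ are both transitive, every rank-one operator would be a norm limit of operators in $\fW R\fW$.

\begin{theorem}\label{T:transfer}
If $\fA$ has a minimal system with coefficients in a proper transitive algebra $\fW$, then $\widehat\fW$ is a proper transitive algebra containing $\fA$.
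\end{theorem}

\begin{proof}
Let $0\ne x\in\cX$. By observability some $C_ja'x$ is nonzero, so $\fW C_ja'x$ is dense in $\cE$. The closure of $\widehat\fW x$ thus contains every $\Ran aB_k$, and it equals $\cX$ by controllability. So $\widehat\fW$ is transitive. Some $C_j$ and some $B_k$ are nonzero. If $\widehat\fW$ were $\cL(\cX)$, then \eqref{back} would place a rank-one operator in $\fW$.
\end{proof}

If the coefficients are {\em scalar}, that is, multiples of $I_\cE$, then the construction applies to every $\fW$ at once. Recall that an algebra is {\em $n$-transitive} if and only if no nonzero operator of rank at most $n$ annihilates it under the trace pairing (see \cite{DMR}).

\begin{proposition}\label{P:universal}
Suppose that $\fA$ has a minimal system over $\ell^2$ with scalar coefficients. Then $\fW\mapsto\widehat\fW$ is an order embedding of the set of all weakly closed algebras on $\ell^2$ into the set of weakly closed algebras containing $\fA$. For every $n$, the algebra $\widehat\fW$ is $n$-transitive if and only if $\fW$ is.
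\end{proposition}

\begin{proof}
By minimality some coefficient $C_jaB_k$ equals $\lambda I$ with $\lambda\neq0$. Put $C=\lambda^{-1}C_ja$ and $B=B_k$. Then $CB=I$ and $B\fW C\subset\widehat\fW$, so \eqref{back} gives $C\widehat\fW B=\fW$. This proves the first assertion. If $\rho\ne0$ has finite rank and annihilates $\fW$, then $B\rho C$ is nonzero and annihilates $\widehat\fW$. If $\sigma\ne0$ has finite rank and annihilates $\widehat\fW$, then all the operators $C_ja'\sigma aB_k$ annihilate $\fW$, and by minimality one of them is nonzero. Neither operation increases the rank.
\end{proof}

\section{Minimal systems with scalar coefficients}\label{S:scalar}

For $x,y\in\cX$ let $[x,y]$ be the functional $a\mapsto\langle ax,y\rangle$ on $\fA$. Let $\cD$ be a dense linear manifold in $\cX$. Let $Q$ be a normed space of linear functionals on $\fA$ which contains $[x,y]$ for all $x,y\in\cD$, and on which evaluation at each $a\in\fA$ is continuous. Evaluation at $I$ gives a constant $c$ with
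\begin{equation}\label{inner}
|\langle x,y\rangle|\le c\,\|[x,y]\|_Q\qquad(x,y\in\cD).
\end{equation}
Call $\varphi\in Q$ {\em attainable} if for every finite set $\Lambda\subset\cD$ and every $\eps>0$ there are $u,v\in\cD$ of norm at most $1$ such that
\begin{equation}\label{attain}
\|[u,v]-\varphi\|_Q<\eps,\qquad\|[u,w]\|_Q<\eps,\qquad\|[w,v]\|_Q<\eps\qquad(w\in\Lambda).
\end{equation}
We say that $\fA$ has {\em property} (X) if $\cD$ and $Q$ can be chosen so that every $\varphi$ with $\|\varphi\|_Q<1$ is attainable. When $\fA$ is weak-$*$ closed, $\cD=\cX$ and $Q$ is the predual, this is property $X_{0,1}$ of \cite{ABFP,BFP}. The freedom to use other norms will give the sharp exponents in Theorem \ref{T:main}. The next two lemmas are standard for $X_{0,1}$.

\begin{lemma}\label{L:convex}
The attainable functionals form a closed absolutely convex subset of $Q$.
\end{lemma}

\begin{proof}
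Only convexity needs an argument. Let $\varphi_1,\varphi_2$ be attainable and $0<t<1$. Choose $u_1,v_1$ for $\varphi_1$ and $\Lambda$, and then $u_2,v_2$ for $\varphi_2$ and $\Lambda\cup\{u_1,v_1\}$. The vectors $u=\sqrt t\,u_1+\sqrt{1-t}\,u_2$ and $v=\sqrt t\,v_1+\sqrt{1-t}\,v_2$ satisfy \eqref{attain} for $t\varphi_1+(1-t)\varphi_2$ with $2\eps$ in place of $\eps$. By \eqref{inner} their norms are at most $\sqrt{1+c\eps}$. Divide them by this number and take $\eps$ small.
\end{proof}

\begin{lemma}\label{L:finite}
Suppose that $\fA$ has property {\rm(X)}. Let $(\varphi_{pq})$ be a finite matrix over $Q$, and let $\sigma_{pq},\tau_{pq}>0$ satisfy $\sigma_{pq}\tau_{pq}>\|\varphi_{pq}\|_Q$. Then for every finite $\Lambda\subset\cD$ and $\eps>0$ there are $u_p,v_q\in\cD$ with $\|u_p\|\le\sum_q\sigma_{pq}$ and $\|v_q\|\le\sum_p\tau_{pq}$ such that
$$
\|[u_p,v_q]-\varphi_{pq}\|_Q<\eps,\qquad\|[u_p,w]\|_Q<\eps,\qquad\|[w,v_q]\|_Q<\eps\qquad(w\in\Lambda).
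$$
\end{lemma}

\begin{proof}
Each $\varphi_{pq}/(\sigma_{pq}\tau_{pq})$ is attainable. Taking the pairs $(p,q)$ in turn and rescaling, choose $u_{pq},v_{pq}$ of norms at most $\sigma_{pq},\tau_{pq}$ which satisfy \eqref{attain} for $\varphi_{pq}$, with a tolerance $\eps'$ and with all previously chosen vectors added to $\Lambda$. Then $\|[u_{pq},v_{p'q'}]\|_Q<\eps'$ whenever $(p,q)\ne(p',q')$. For small $\eps'$, the vectors $u_p=\sum_qu_{pq}$ and $v_q=\sum_pv_{pq}$ are as required.
\end{proof}

\begin{theorem}\label{T:scalar}
If $\fA$ has property {\rm(X)}, then it has a system over $\ell^2$ with scalar coefficients such that $\bigvee_k\Ran B_k=\cX$ and $\bigcap_j\Ker C_j=\{0\}$.
\end{theorem}

\begin{proof}
An {\em array} of size $(\kappa,\kappa',n)$ consists of vectors $x_{k,i},y_{j,i}\in\cD$ and functionals $F_{kj}\in Q$, for $k\le\kappa$, $j\le\kappa'$ and $i\le n$. Its {\em errors} are the functionals
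$$
[x_{k,i},y_{j,i'}]-\delta_{ii'}F_{kj},
$$
and its {\em defect} is the largest of their norms. In the limit the $x_{k,i}$ will be the columns of $B_k$, and the $y_{j,i}$ those of $C_j^*$. We describe four operations on arrays. None of them changes an $F_{kj}$ once it has been defined. Each uses Lemma \ref{L:finite}, with $\Lambda$ containing all the finitely many vectors that have occurred so far, and with $\eps$ as small as we please.

\smallskip
\textbf{Step 1: adjoining a given $h\in\cD$ to the span of the $x_{k,i}$.} Include $h$ in $\Lambda$ and put
$$
F_{\kappa+r,j}=[h,y_{j,r}]\quad(1\le r\le n),\qquad F_{\kappa+n+1,j}=0.
$$
Apply the lemma with $p=(r,i)$, $q=(j,i')$ and $\varphi_{pq}=\delta_{ii'}F_{\kappa+r,j}$. By taking the $\sigma_{pq}$ large we may make $\sum_{p,q}\tau_{pq}$ as small as we please. Replace $y_{j,i}$ by $y_{j,i}+v_{j,i}$, keep the old $x_{k,i}$, and put
$$
x_{\kappa+r,i}=u_{r,i}\quad(r\le n),\qquad x_{\kappa+n+1,1}=h-\sum_{r=1}^nu_{r,r},\qquad x_{\kappa+n+1,i}=0\quad(i>1).
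$$
The old errors change by less than $\eps$. The errors involving $x_{\kappa+r,i}$ with $r\le n$ have norm less than $2\eps$. Finally, $[x_{\kappa+n+1,1},\,y_{j,i}+v_{j,i}]$ is within $(2n+1)\eps$ of
$$
F_{\kappa+i,j}-\sum_{r=1}^n\delta_{ri}F_{\kappa+r,j}=0.
$$
We obtain an array of size $(\kappa+n+1,\kappa',n)$ in which $h$ is the sum of $n+1$ of the entries $x_{k,i}$. The increase in the defect and the total displacement of the old vectors are arbitrarily small.

\smallskip
\textbf{Step 2: adjoining $h$ to the span of the $y_{j,i}$.} This is Step 1 with the two sides interchanged, starting from $F_{k,\kappa'+r}=[x_{k,r},h]$. It increases $\kappa'$ by $n+1$.

\smallskip
\textbf{Step 3: increasing $n$.} Define $\sigma_{kj}$ and $\tau_{kj}$ by
\begin{equation}\label{weights}
\sigma_{kj}\tau_{kj}=\|F_{kj}\|_Q+1,\qquad\sigma_{kj}=2^{-j}\ \text{ if }j\ge k,\qquad\tau_{kj}=2^{-k}\ \text{ if }j<k.
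\end{equation}
Apply the lemma to the matrix $(F_{kj})$ and put $x_{k,n+1}=u_k$, $y_{j,n+1}=v_j$. The old vectors do not move, and the new errors have norm less than $\eps$. By \eqref{inner} we may also arrange that
\begin{equation}\label{orth}
|\langle u_k,w\rangle|\le4^{-n},\qquad|\langle w,v_j\rangle|\le4^{-n}\qquad(w\in\Lambda).
\end{equation}

\smallskip
\textbf{Step 4: reducing the defect.} Suppose that there are $m$ vectors on each side and that the defect is less than $\beta^2$. Apply the lemma to the negatives of the errors, with $p=(k,i)$, $q=(j,i')$ and $\sigma_{pq}=\tau_{pq}=\beta$. Add $u_{k,i}$ to $x_{k,i}$ and $v_{j,i}$ to $y_{j,i}$. The new defect is less than $3\eps$, and the displacements of all the vectors add up to at most $2m^2\beta$.

\smallskip
Now put $\kappa_1=1$, $\kappa_{n+1}=\kappa_n+n+1$, $m_n=n\kappa_n$ and $\beta_n=2^{-n}m_{n+1}^{-2}$. Fix a sequence $(h_n)$ in $\cD$, every tail of which is dense in $\cX$. Start with the zero array of size $(1,1,1)$. In round $n$ we are given an array of size $(\kappa_n,\kappa_n,n)$ with defect less than $\beta_n^2$. Perform Steps 1 and 2 with $h=h_n$, and then Step 3, keeping the defect below $\beta_n^2$ and the total displacement below $2^{1-n}$. Step 4 then gives an array of size $(\kappa_{n+1},\kappa_{n+1},n+1)$ with defect less than $\beta_{n+1}^2$. The total displacement in round $n$ is at most $2^{2-n}$.

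Each entry therefore converges in $\cX$, and from now on $x_{k,i}$ and $y_{j,i}$ denote the limits. Since the defects tend to zero and evaluations are continuous on $Q$,
\begin{equation}\label{biorth}
\langle ax_{k,i},y_{j,i'}\rangle=\delta_{ii'}F_{kj}(a)\qquad(a\in\fA).
\end{equation}
The vector $h_n$ is within $2^{3-n}$ of the span of the $x_{k,i}$, and also of the span of the $y_{j,i}$. Hence both spans are dense.

It remains to prove boundedness. Fix $k$. For all but finitely many $i$, the entry $x_{k,i}$ was created in Step 3 of round $i-1$. Let $\xi_i$ be its value at that moment. By \eqref{weights}, $\|\xi_i\|\le\sum_{j=1}^\infty\sigma_{kj}$, which is finite and independent of $i$. By \eqref{orth}, $|\langle\xi_i,\xi_{i'}\rangle|\le4^{1-i}$ for $i'<i$. The Gram matrix of $(\xi_i)$ is thus the sum of a bounded diagonal matrix and a matrix with summable entries. Moreover $\sum_i\|x_{k,i}-\xi_i\|<\infty$. It follows that $B_ke_i=x_{k,i}$ defines a bounded operator on $\ell^2$, where $(e_i)$ is the standard basis. In the same way $C_j^*e_i=y_{j,i}$ defines a bounded operator. Now \eqref{biorth} says that $C_jaB_k=F_{kj}(a)I$.
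\end{proof}

\section{A proper transitive algebra on the coefficient space}\label{S:seed}

In this section we prove Theorem \ref{T:I2}(1). No novelty is claimed for the statement. As in \cite{O1}, multiplication operators over a Cantor set serve to localize the problem. The finite-dimensional ingredient is a transitive linear space of matrices, obtained by duality as in \cite{DMR}.

\begin{proof}[Proof of Theorem \ref{T:I2}(1)]
We construct finite-dimensional spaces $E_l$, each carrying two Hilbert norms $\|\cdot\|$ and $\|\cdot\|'$, an algebra $\fA_l\subset\cL(E_l)$, two vectors $x_1,x_2$ and two linear forms $y_1,y_2$. The functional
$$
\rho_l(a)=y_1(ax_1)+y_2(ax_2)
$$
will vanish on $\fA_l$. Begin with $E_0=\C^2$, both norms standard, $\fA_0=\C I$ and $\rho_0(a)=a_{11}-a_{22}$.

\smallskip
\textbf{The inductive step.} Let $e_1,\dots,e_N$ be a basis of $E_l$, and let $K$ be a vector space with basis $g_0$, $g_{ir}$ ($i=1,2$; $r\le N$). Stars denote dual bases. On $G=E_l\otimes K$ put
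$$
\Big\|\sum_\nu\xi_\nu\otimes g_\nu\Big\|^2=\|\xi_0\|^2+\sum_{\nu\ne0}\|\xi_\nu\|^{\prime\,2},\qquad
\Big\|\sum_\nu\xi_\nu\otimes g_\nu\Big\|^{\prime\,2}=\sum_\nu\|\xi_\nu\|^{\prime\,2}.
$$
Let $E_{l+1}=G\oplus G$, with
$$
\|(\xi,\zeta)\|^2=\tfrac12\big(\|\xi\|^2+\|\zeta\|^2\big),\qquad\|(\xi,\zeta)\|^{\prime\,2}=\|\xi\|^{\prime\,2}+\eps^2\|\zeta\|^{\prime\,2},
$$
where $\eps>0$ is chosen last. Unless otherwise stated, metric notions refer to $\|\cdot\|$. Embed $E_l$ isometrically in $E_{l+1}$ by $\xi\mapsto(\xi\otimes g_0,\xi\otimes g_0)$. Extend operators by $a\mapsto(a\otimes I)\oplus(a\otimes I)$, and extend linear forms by zero on $E_l^\perp$. For $\eta>0$ put
$$
\tilde x_i=x_i\otimes g_0+\eta\sum_re_r\otimes g_{ir},\qquad\tilde y_i=y_i\otimes g_0^*+\eta\sum_re_r^*\otimes g_{ir}^*.
$$
The new vectors are $(\tilde x_i,\,x_i\otimes g_0)$, and the new forms are $(\xi,\zeta)\mapsto\frac12\big((y_i\otimes g_0^*)(\xi)+\tilde y_i(\zeta)\big)$. For $\eta=0$ these are the old ones. Fix $\eta>0$ so small that each moves by at most $2^{-l}$.

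For $c\in\cL(E_l)$ consider the functional $R_c(t)=\sum_i\tilde y_i((c\otimes t)\tilde x_i)$ on $\cL(K)$. Its matrix of coefficients has $\eta^2(c\oplus c)$ as a submatrix, so it never has rank one. Put
$$
\cN_0=\bigcap_c\Ker R_c,\qquad\cN=\cL(E_l)\otimes\cN_0.
$$
The $R_c$ form a linear space, so they are the only functionals vanishing on $\cN_0$. If $\xi,\zeta\in G$ are nonzero, then for a suitable $c$ of rank one the functional $t\mapsto\langle(c\otimes t)\xi,\zeta\rangle$ is nonzero. It has rank one, and hence does not vanish on $\cN_0$. By compactness there is $\gamma>0$ with
\begin{equation}\label{gamma}
\max\{|\langle b\xi,\zeta\rangle|\colon b\in\cN,\ \|b\|\le1\}\ge\gamma\|\xi\|\|\zeta\|\qquad(\xi,\zeta\in G).
\end{equation}
Let $\fA_{l+1}$ be the algebra of all operators
\begin{equation}\label{tri}
\begin{bmatrix}a\otimes I&0\\ b&a'\otimes I\end{bmatrix},\qquad a,a'\in\fA_l,\quad b\in\cN.
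\end{equation}
It contains $\fA_l$. For $b\in\cN$ and arbitrary $a,a'\in\cL(E_l)$, the value of $\rho_{l+1}$ on the matrix in \eqref{tri} is $\frac12(\rho_l(a)+\rho_l(a'))$. Thus $\rho_{l+1}$ extends $\rho_l$ and vanishes on $\fA_{l+1}$. Write $\hat b$ for the matrix with $a=a'=0$. Choose $\eps$ so small that $\hat b$ has norm at most $\gamma$ on $(E_{l+1},\|\cdot\|')$ whenever $\|b\|\le1$.

\smallskip
\textbf{The limit.} Let $\cE$ be the completion of $\bigcup_lE_l$, and fix $l$. For $n\ge0$ the space $E_{l+1+n}$ is a direct sum of copies of $E_{l+1}$, orthogonal in both norms. A copy is specified by choosing, at each of the $n$ steps, one of the two halves and one basis vector $g_\nu$. Call it {\em principal} if $g_0$ is always chosen. By induction, $\|\cdot\|'$ restricts on every copy to a multiple of $\|\cdot\|'$, while $\|\cdot\|$ restricts to $2^{-n/2}\|\cdot\|$ on the $2^n$ principal copies and to a multiple of $\|\cdot\|'$ on the others. The embeddings respect the division into principal and other copies. Hence
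\begin{equation}\label{split}
\cE=L^2(\Omega;E_{l+1})\oplus{\mathcal Z}_l,
\end{equation}
where $\Omega=\{0,1\}^{\mathbb N}$ carries the uniform product measure and records the halves chosen. An operator on $E_{l+1}$ acts on each copy separately, so it extends boundedly to $\cE$. Let $\fW$ be the weak closure of $\bigcup_l\fA_l$.

The vectors $x_i$ and the forms $y_i$ converge in norm as $l\to\infty$. Their limits define a weakly continuous functional on $\cL(\cE)$ which extends every $\rho_l$. It is nonzero and vanishes on $\fW$, so $\fW\ne\cL(\cE)$.

\smallskip
\textbf{Transitivity.} Suppose that $\langle W\xi,\zeta\rangle=0$ for all $W\in\fW$. According to \eqref{split}, write $\xi=(\xi^0,\xi^1)\oplus\xi''$ with $\xi^0,\xi^1\in L^2(\Omega;G)$, and likewise for $\zeta$. Let $b(\theta)$ be a function on $\Omega$, depending on finitely many coordinates, with values in the unit ball of $\cN$. The projections onto the halves at all later steps belong to $\fW$. So $\fW$ contains the operator acting as $\hat b(\theta)$ on every copy whose halves are given by $\theta$. This is a multiplication operator on the first summand in \eqref{split}, and it has norm at most $\gamma$ on ${\mathcal Z}_l$. Therefore
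$$
\frac12\Big|\int_\Omega\langle b(\theta)\xi^0(\theta),\zeta^1(\theta)\rangle\,d\theta\Big|\le\gamma\|\xi''\|\|\zeta''\|.
$$
Approximate $\xi^0$ and $\zeta^1$ in $L^2$ by functions of finitely many coordinates, and choose $b$ pointwise by \eqref{gamma}. This gives
$$
\frac12\int_\Omega\|\xi^0(\theta)\|\,\|\zeta^1(\theta)\|\,d\theta\le\|\xi''\|\|\zeta''\|.
$$
For vectors $\xi,\zeta$ in $E_l$, the two sides would equal $\frac12\|\xi\|\|\zeta\|$ and $0$. Both sides are Lipschitz functions of $(\xi,\zeta)$ on bounded sets, uniformly in $l$. Letting $l\to\infty$ we obtain $\|\xi\|\|\zeta\|=0$. Hence $\fW$ is transitive.
\end{proof}

Theorems \ref{T:transfer}, \ref{T:scalar} and \ref{T:I2}(1) now give the following.

\begin{corollary}\label{C:X}
Every algebra with property {\rm(X)} is contained in a proper transitive algebra.
\end{corollary}

This applies, for example, to every contraction of class ${\mathbb A}_{\aleph_0}$, since the weak-$*$ closed algebra generated by such a contraction has property $X_{0,1}$ \cite{ABFP,BFP}.

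\section{Shifts on weighted Fock spaces and on spaces of analytic functions}\label{S:shifts}

In this section $\fA$ is the algebra of polynomials in the shifts, identified with the polynomials themselves. We take $\cD$ to be the polynomials in $\cX$, and $Q$ to be the space of functionals which vanish on all but finitely many monomials. Clearly $[x,y]\in Q$ for $x,y\in\cD$. Only the norm on $Q$ remains to be chosen. We begin with commuting variables, and write $p_m$ for the homogeneous part of $p$ of degree $m$.

\begin{proposition}\label{P:comm}
Let $\cX$ be a Hilbert space completion of $\C[\lambda_1,\dots,\lambda_d]$ in which the shifts are bounded and homogeneous polynomials of different degrees are orthogonal. Let $\Gamma\subset\C^d$ be a compact set on which no nonzero homogeneous polynomial vanishes identically. Suppose that for each $\zeta\in\Gamma$, evaluation at $\zeta$ has norm $\omega_n^{-1/2}$ on the homogeneous polynomials of degree $n$, where $\omega$ is a weight with $\omega_n\to0$. Then $\fA$ has property {\rm(X)}.
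\end{proposition}

\begin{proof}
The functionals $\psi_{m,\zeta}(p)=p_m(\zeta)$, with $m\ge0$ and $\zeta\in\Gamma$, span $Q$. Let $\|\varphi\|_Q$ be the infimum of $\sum|c_i|$ over all finite representations $\varphi=\sum c_i\psi_{m_i,\zeta_i}$. Then $|\varphi(p)|\le\|\varphi\|_Q\max_m\max_\Gamma|p_m|$, so this is a norm and evaluations are continuous. By Lemma \ref{L:convex} it suffices to show that each $\psi_{m,\zeta}$ is attainable.

Let $u_n$ be the homogeneous unit vector of degree $n$ with $\langle p,u_n\rangle=\omega_n^{1/2}p_n(\zeta)$ for all $p$. Then $u_n(\zeta)=\omega_n^{-1/2}$, and so
$$
[u_n,u_{n+m}]=(\omega_{n+m}/\omega_n)^{1/2}\,\psi_{m,\zeta}\longrightarrow\psi_{m,\zeta}\qquad(n\to\infty).
$$
If $w$ is homogeneous of degree $r<n$, then $[u_n,w]=0$ and
$$
[w,u_{n+m}]=\omega_{n+m}^{1/2}\,w(\zeta)\,\psi_{n+m-r,\zeta},
$$
which tends to zero in $Q$.
\end{proof}

The proposition applies to $\cH_\omega({\mathbb B}^d)$ whenever $\omega_n\to0$, with $\Gamma$ the unit sphere. It also applies to $H^2({\mathbb D}^d)$ for $d\ge2$, with $\Gamma={\mathbb T}^d$ and $\omega_n^{-1}=\binom{n+d-1}{d-1}$.

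We turn to noncommuting variables. On the unweighted Fock space, property $X_{0,1}$ is due to Bercovici \cite{Ber}.

\begin{proposition}\label{P:free}
Let $d\ge2$ and let $\omega$ be a weight with $\sum_n\omega_n^{-1}=\infty$. Then the algebra of polynomials in the shifts on $H^2_\omega(\cF_d)$ has property {\rm(X)}.
\end{proposition}

\begin{proof}
The subscript $0$ will refer to the unweighted Fock space. Let $\|p\|_\infty$ be the norm on that space of the left multiplication operator $M_p$, and put
$$
\|\varphi\|_Q=\sup\{|\varphi(p)|\colon\|p\|_\infty\le1\}.
$$
Consider the functionals $\psi_{x,y}(p)=\langle px,y\rangle_0$, where $x,y$ are polynomials with $\|x\|_0<1$ and $\|y\|_0<1$. A linear functional on $Q$ is given by a formal power series $S$. If it is bounded by $1$ on all the $\psi_{x,y}$, then $S$ is a Schur-class multiplier. The Fej\'er means of $S$ are then polynomials with $\|p\|_\infty\le1$ which converge to $S$ coefficientwise, so the functional is bounded by $1$ on the unit ball of $Q$. By the Hahn--Banach theorem and Lemma \ref{L:convex}, it suffices to show that each $\psi_{x,y}$ is attainable.

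For integers $N<M$ put $c_m=1-m/M$ and $t^2=\sum_mc_m^2/\omega_m$. Here and below, $m$ runs over $N\le m<M$. Define
$$
u=\frac1t\sum_{\alpha,m}\frac{c_m}{\omega_m}\,x_\alpha\,z^\alpha z_2z_1^m,\qquad
v=\frac1t\sum_{\alpha,m}\frac{c_m}{\omega_{|\alpha|+m+1}}\,y_\alpha\,z^\alpha z_2z_1^m.
$$
The monomial $z^\alpha z_2z_1^m$ determines both $\alpha$ and $m$. Hence $\langle pu,v\rangle=\langle px,y\rangle_0$, that is, $[u,v]=\psi_{x,y}$. Also $\omega_{|\alpha|+m+1}/\omega_m\to1$ as $m\to\infty$ for each of the finitely many $\alpha$ involved. So $\|u\|\le1$ and $\|v\|\le1$ once $N$ is large, whatever $M$ is. Fix such an $N$ which exceeds the degree of every $w\in\Lambda$. Then $[u,w]=0$, and
\begin{equation}\label{cross}
[w,v](p)=\frac1t\sum_\alpha\overline{y_\alpha}\sum_mc_m\,(pw)_{\alpha21^m}.
\end{equation}

Fix $\alpha$, and let $q$ be the polynomial with coefficients $q_\beta=(pw)_{\alpha2\beta}$. On the unweighted space we have $M_{(S_j^L)^*f}=(S^L_j)^*(M_f-f_\emptyset I)$. Applying this $|\alpha|+1$ times gives
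$$
\|q\|_\infty\le2^{|\alpha|+1}\|p\|_\infty\|w\|_\infty.
$$
Compressing $M_q$ to the span of the powers of $z_1$ shows that the polynomial $q(\lambda,0,\dots,0)$ is bounded by $\|q\|_\infty$ on the closed disk. The inner sum in \eqref{cross} is a Fej\'er mean of this polynomial at $\lambda=1$ with its first $N$ terms removed. Its modulus is therefore at most $(N+1)\|q\|_\infty$. Thus $t\,\|[w,v]\|_Q$ is bounded independently of $M$. Since $\sum\omega_n^{-1}=\infty$, we have $t\to\infty$ as $M\to\infty$, and \eqref{attain} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:real}]
By Propositions \ref{P:comm} and \ref{P:free}, Theorem \ref{T:scalar} applies. Multiply the operators it provides by positive constants so that $\sum_k\|B_k\|$ and $\sum_j\|C_j\|$ are finite. Let $B$ be the row of the $B_k$ and $C$ the column of the $C_j$. Each coefficient of $C(I-Z(z)A)^{-1}B$ is then a bounded block matrix whose blocks are multiples of $I_{\ell^2}$.
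\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
The property fails for $s<0$ in (1), and for $s\le1$ in (2), by Propositions \ref{P:comm} and \ref{P:free} and Corollary \ref{C:X}. In all these spaces a multiplier is the weak limit of its Fej\'er means, so a weakly closed algebra containing the shifts contains all multipliers.

If $s\ge0$, the sequence $(n+1)^{-s}$ is logarithmically convex. By Kaluza's lemma, $\cH_\omega({\mathbb B}^d)$ then has a complete Nevanlinna--Pick kernel (see \cite[Chapter 7]{AM}), and Theorem \ref{T:I1}(4) applies.

Finally let $s>1$ in (2). The sums $\sum_{k=0}^n\omega_n/(\omega_k\omega_{n-k})$ are bounded, and $\|fg\|_0=\|f\|_0\|g\|_0$ for homogeneous $f$ and $g$. By the Cauchy--Schwarz inequality, multiplication is bounded on $\cX=H^2_\omega(\cF_d)$. Let $\fW$ be a weakly closed transitive algebra containing the shifts. Then $\fW1=\cX$, and we may use the usual argument for strictly cyclic algebras (cf.\ \cite{Lam}). The set of $x$ with $\fW x=\cX$ is nonempty, and it is open because the surjections are open in $\cL(\fW,\cX)$. It therefore meets every nonzero orbit of $\fW$, so it contains every nonzero vector. By the Rickart--Yood theorem, an algebra with this property is weakly dense (see \cite[Chapter 8]{RR}).
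\end{proof}

We record two further consequences.

\begin{corollary}
\begin{enumerate}
\item For $d\ge2$, the algebra $H^\infty({\mathbb D}^d)$ acting on $H^2({\mathbb D}^d)$ is contained in a proper transitive algebra.
\item If the weight $\omega$ is nonincreasing, then the shift tuple on $\cH_\omega({\mathbb B}^d)$ has the transitive algebra property if and only if $\cH_\omega({\mathbb B}^d)$ is the Drury--Arveson space with an equivalent norm.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (1), and part (2) when $\omega_n\to0$, follow from Proposition \ref{P:comm} and Corollary \ref{C:X}. If $\inf\omega_n>0$, the norms are equivalent and Theorem \ref{T:I1}(4) applies.
\end{proof}

In particular, an injective hyponormal unilateral weighted shift of norm one has the transitive algebra property if and only if it is similar to the unweighted shift.

\section{The density theorem for row isometries}\label{S:row}

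Let $d\ge2$, and let $\bV=(V_1,\dots,V_d)$ be a row isometry on $\cX$, so that $V_i^*V_j=\delta_{ij}I$. Let $\fS$ be the weakly closed algebra and $\fM$ the von Neumann algebra generated by $\bV$. The tuple is {\em analytic} if $S^L_j\mapsto V_j$ extends to an isometric weak-$*$ homeomorphic isomorphism of the multiplier algebra of $H^2(\cF_d)$ onto $\fS$. We need the following known facts.

\begin{theorem}\label{T:structure}
\begin{enumerate}
\item There is a largest projection $P\in\fS$ for which $P\fS P$ is self-adjoint, and $P\fS P=P\fM P$. The subspace $\Ker P$ is invariant for $\bV$, and if it is nonzero, then the restriction of $\bV$ to it is analytic \cite{DKP}.
\item The restriction of an analytic row isometry to a nonzero reducing subspace is analytic \cite{K2}.
\item If $\bV$ is analytic, then $\fS$ has property $X_{0,1}$ \cite{K1}.
\end{enumerate}
\end{theorem}

Part (2) is a consequence of the equivalence of analyticity and absolute continuity proved in \cite{K2}. We regard $P\fS P$ as a von Neumann algebra on $\Ran P$. The next theorem says that for $d\ge2$ the density theorem holds only when Theorem \ref{T:I1}(2) forces it.

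\begin{theorem}\label{T:row}
The row isometry $\bV$ has the transitive algebra property if and only if the commutant of $P\fS P$ has a nonzero finite type {\rm I} direct summand.
\end{theorem}

\begin{proof}
Suppose that there is such a summand. We may take it to be of type ${\rm I}_n$ with $n<\infty$. The corresponding summand of $P\fM P$ is of type I, so it contains a nonzero abelian projection $p$. Then $p\fM p\subset\fS$ is abelian, of uniform multiplicity $n$ on $\Ran p$. If $\fW\supset\fS$ is weakly closed and transitive, then $p\fW p$ is a weakly closed transitive algebra on $\Ran p$. By Theorem \ref{T:I1}(2) it equals $\cL(\Ran p)$. Thus $\fW$ contains a rank-one operator, and $\fW=\cL(\cX)$.

Suppose now that there is no such summand. Let $P_0$ be the central support of $P$ in $\fM$, so that $P_0\fM'$ is isomorphic to the commutant of $P\fM P$. There is a decomposition into reducing subspaces
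$$
\cX=\cX_1\oplus\cX_2\oplus\cX_3,\qquad\cX_1=\Ker P_0,
$$
such that $\fM'$ is properly infinite on $\cX_2$ and of type ${\rm II}_1$ on $\cX_3$. We omit any summand which is zero. Let $\fA$ be the algebra of polynomials in $\bV$.

On $\cX_1$ the tuple is analytic. By Theorems \ref{T:structure} and \ref{T:scalar}, the restriction of $\fA$ has a minimal system over $\ell^2$ with scalar coefficients. The space $\cX_2$ has the form ${\mathcal K}\otimes\ell^2$, with $\fA$ acting on the first factor. Such a system is given there by $B_ke=f_k\otimes e$ and $C_j=B_j^*$, where $(f_k)$ is an orthonormal basis of $\mathcal K$. The union of minimal systems for the summands is a minimal system for their direct sum, and its mixed coefficients are zero. If $\cX_3=\{0\}$, then Theorems \ref{T:transfer} and \ref{T:I2}(1) finish the proof.

If $\cX_3\ne\{0\}$, then $\fM'|_{\cX_3}$ contains a unital copy of $\mathcal R$. Let $Y\in\mathcal R$ be the operator of Theorem \ref{T:I2}(2), and let $\fW$ be its commutant in $\cL(\cX_3)$. Then $\fW$ contains $Y$ and ${\mathcal R}'$. The projection onto an invariant subspace of $\fW$ therefore lies in $\mathcal R$ and is invariant for $Y$. Since $Y$ is not scalar, $\fW$ is a proper transitive algebra, and it contains $\fA|_{\cX_3}$. Identify $\ell^2$ with $\cX_3$, and add to the previous systems the inclusion of $\cX_3$ and the projection onto $\cX_3$. This gives a minimal system for $\fA$ with coefficients in $\fW$, and Theorem \ref{T:transfer} applies.
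\end{proof}

\end{document}
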